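# Competition in anisotropic media: segregated states and the optimality of the Evans–Krylov theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of convex uniformly elliptic equations are $C^{2,\alpha}$ for a small $\alpha>0$, and it has been asked whether they are always $C^{2,1}$. We show that they are not, by viewing a solution of a Bellman equation as a segregated state of strongly competing species. In dimension $n\ge4$, two operators suffice to produce every exponent $\alpha\in(0,1)$, so that the Evans–Krylov theorem cannot be improved. This dimension is sharp for two operators: in dimension three, solutions are $C^{2,1/2}$ whatever the ellipticity. Regularity $C^{2,1}$ also fails for three operators in the plane, and for Pucci's equation in dimension three with ellipticity ratio close to one.

## Introduction

Girardin and Nadin [7] studied two competitors with different motilities as the competition rate $k$ tends to infinity. A linear combination of the two equations does not involve $k$. In the limit it becomes a scalar free boundary problem whose two phases diffuse differently. They built its stationary solutions by gluing two one-phase solutions, and the matching of the slopes selects the admissible parameters.

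Suppose now that each species is the more motile one in some directions. The stationary model is
$$L_1U_k=kU_kV_k,\qquad L_2V_k=kU_kV_k,\tag{$\mathcal P_k$}$$
where $L_1,L_2$ are elliptic operators with constant coefficients. The same cancellation leads to
$$L_1u_1=L_2u_2,\qquad u_1,u_2\ge0,\qquad u_1u_2=0.\tag{$\mathcal S$}$$
This problem is also satisfied by second derivatives of the solutions of the Bellman equation
$$\max_{1\le j\le m}L_jw=0\tag{$\mathcal B_m$}$$
with $m=2$, an equation studied by Brezis and Evans [1]. The correspondence is the starting point of Caffarelli, De Silva and Savin [3].

By the theorem of Evans [5] and Krylov [9], solutions of $(\mathcal B_m)$, and of any convex uniformly elliptic equation, are $C^{2,\alpha}$ for some small $\alpha$. One-dimensional transitions between two operators limit the regularity to $C^{2,1}$. Is this the true regularity? Is there at least an exponent independent of the ellipticity? The question of the optimal regularity is raised in [3] and, in particular for Pucci's equation, in [6, Section 4.5].

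In [3], $C^{2,1}$ regularity is proved for two operators in the plane. For a *parabolic* Bellman equation, Caffarelli and Stefanelli [4] found a self-similar counterexample to the corresponding regularity; see also [8]. Safonov [11] showed that the Krylov–Safonov exponent is necessarily small, and Nadirashvili, Tkachev and Vlăduţ [10] constructed non-classical solutions of non-convex equations. To our knowledge, no solution of a convex uniformly elliptic equation $F(D^2w)=0$ was known to lie outside $C^{2,1}$.

We answer both questions negatively. We glue one-phase solutions on cones, and the matching condition selects the degree of homogeneity. This resembles the gluing on half-lines in [7].

Section 1 states the results. Section 2 constructs singular solutions by gluing, Section 3 proves regularity in dimension three, and Section 4 deals with Pucci's equation.

## 1. Preliminaries and main results

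### 1.1. Preliminaries

**1.1.1. Conventions.**

- An *operator* is $L=\operatorname{tr}(AD^2)$ with $A$ constant, symmetric and positive definite.
- The *ellipticity ratio* of $(\mathcal B_m)$ is the quotient of the largest by the smallest eigenvalue of all its matrices.
- Solutions are viscosity solutions. Constants $C,c>0$ may change from line to line.
- For a symmetric matrix $M$, $\|M\|_*$ is the sum of the absolute values of its eigenvalues. Pucci's equation with constants $\lambda<\Lambda$ reads
$$\Delta w+\delta\|D^2w\|_*=0,\qquad \delta=\frac{\Lambda-\lambda}{\Lambda+\lambda}.\tag{$\mathcal M_\delta$}$$

**1.1.2. The Evans–Krylov theorem.** We use it in the following form [2, Chapter 6]. Let $F$ be convex and uniformly elliptic, with $F(0)=0$. There is $\bar\alpha>0$, depending on $n$ and the ellipticity constants, such that bounded solutions of $F(D^2w)=0$ in $B_1$ satisfy $\|w\|_{C^{2,\bar\alpha}(B_{7/8})}\le C\|w\|_{L^\infty(B_1)}$.

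### 1.2. The main theorem

**Theorem 1.1.**

1. *Let $n\ge4$ and $\alpha\in(0,1)$. There are two operators and a solution $w\in C^{2,\alpha}_{loc}(\mathbb R^n)$ of $(\mathcal B_2)$ which, near the origin, is not $C^{2,\alpha'}$ for any $\alpha'>\alpha$. If instead the ellipticity ratio is any prescribed number larger than $1$, such solutions exist for large $n$ with $\alpha\le Ce^{-cn}$.*
2. *Let $n=3$. For any two operators, bounded solutions of $(\mathcal B_2)$ in $B_1$ satisfy*
$$\|w\|_{C^{2,1/2}(B_{1/2})}\le C(L_1,L_2)\|w\|_{L^\infty(B_1)}.$$
3. *Let $n\ge2$. For any prescribed ellipticity ratio larger than $1$, there are three operators and a solution of $(\mathcal B_3)$ which is not $C^{2,1}$.*
4. *Let $n\ge3$. For all small $\delta>0$, $(\mathcal M_\delta)$ has a solution which is not $C^{2,1}$.*

*Remark.* Together with [3], this decides whether $C^{2,1}$ regularity holds for all equations $(\mathcal B_m)$ in $\mathbb R^n$, for every pair $n,m\ge2$ except $(n,m)=(3,2)$. In that case we only obtain the exponent $1/2$.

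The strategy is as follows. For statements 1 and 3, a reflection exchanges the operators, so the interface is a mirror and the matching reduces to one scalar equation. For statement 2, two Euclidean structures on $\mathbb R^3$ agree on a plane up to a factor, and we use only the segregation on that plane. For statement 4, we perturb the harmonic polynomial $x_1x_2x_3$ and show that its degree decreases.

Adding dummy variables preserves all the examples. It therefore suffices to construct them in even dimension for statement 1, in dimension two for statement 3, and in dimension three for statement 4.

### 1.3. Segregated states

**Lemma 1.2.** *Let $w$ solve $(\mathcal B_2)$. Then $u_1=-L_2w$ and $u_2=-L_1w$ are continuous and solve $(\mathcal S)$. The distribution $\mu=L_1u_1=L_2u_2$ is a non-negative measure supported in $\{u_1=u_2=0\}$.*

*Proof.* Since $w\in C^2$, $(\mathcal B_2)$ means $u_1,u_2\ge0$ and $u_1u_2=0$. The operators commute, so $L_1u_1=L_2u_2$. On the open set $\{u_1>0\}$ we have $u_2=0$, hence $\mu=0$, and likewise on $\{u_2>0\}$. Finally, a continuous non-negative function which is $L_1$-harmonic where it is positive is a subsolution, so $\mu\geq0$. ∎

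### 1.4. Comparison with earlier work on segregation

Pairs of homogeneous functions of degree less than one, with disjoint supports and solving two different elliptic equations, appear in [3] and in Soave–Terracini [12]. Such a pair gives no counterexample by itself, because $(\mathcal S)$ also prescribes the balance of fluxes at every point of the interface.

Soave and Terracini proved Hölder bounds, uniform in $k$, for anisotropic competition systems, with an exponent depending on the operators. Corollary 2.3 shows that this dependence cannot be removed when $n\ge4$.

## 2. Singular segregated states

### 2.1. The one-phase problem

Let $n=2d$ with $d\ge2$, and write $x=(x',x'')\in\mathbb R^d\times\mathbb R^d$ and $\tan\vartheta=|x'|/|x''|$. The function $|x|^\kappa h(\vartheta)$ is harmonic in $\{x''\neq0\}$ if and only if $h$ is regular at $0$ and
$$h''+2(d-1)\cot(2\vartheta)\,h'+\kappa(\kappa+2d-2)h=0\quad\text{in }(0,\pi/2).$$
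The regular solutions form a one-dimensional space and are determined by $h(0)$. Let $H_\kappa=|x|^\kappa h_\kappa(\vartheta)$ be the solution with $h_\kappa(0)=1$, so that $H_\kappa(0,x'')=|x''|^\kappa$.

**Lemma 2.1.** *For every $\alpha>0$,*
$$\Delta''H_{\alpha+2}=-\Delta'H_{\alpha+2}=(\alpha+2)(\alpha+d)H_\alpha,\tag{2.1}$$
$$(x''\cdot\nabla''-x'\cdot\nabla')H_{\alpha+2}=(\alpha+2)|x|^2H_\alpha.\tag{2.2}$$

*Proof.* The function $\Delta''H_{\alpha+2}$ is harmonic, depends only on $(|x'|,|x''|)$, and is homogeneous of degree $\alpha$. It is therefore a multiple of $H_\alpha$, and evaluating at $x'=0$ gives (2.1).

The Laplacian of the left side of (2.2) is $2(\Delta''-\Delta')H_{\alpha+2}=4(\alpha+2)(\alpha+d)H_\alpha$. This is also the Laplacian of the right side. The difference is thus a multiple of $H_{\alpha+2}$, and it vanishes at $x'=0$. ∎

For $\varepsilon\in(0,1)$, let $\lambda_1(\varepsilon)$ be the first Dirichlet eigenvalue of the spherical domain $\{\varepsilon|x'|<|x''|\}\cap\mathbb S^{2d-1}$. Define $\alpha=\alpha(d,\varepsilon)>0$ by
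$$\alpha(\alpha+2d-2)=\lambda_1(\varepsilon).$$
The first eigenfunction is simple, so it depends only on $\vartheta$. Hence
$$H_\alpha>0\ \text{ in }\{\varepsilon|x'|<|x''|\},\qquad H_\alpha=0\ \text{ on }\{\varepsilon|x'|=|x''|>0\}.\tag{2.3}$$

The function $\varepsilon\mapsto\alpha(d,\varepsilon)$ is continuous and increasing. It tends to $2$ as $\varepsilon\to1$, because $H_2=|x''|^2-|x'|^2$. It tends to $0$ as $\varepsilon\to0$, because $\{x''=0\}$ has codimension $d\ge2$ and thus zero capacity. So it takes every value in $(0,2)$.

### 2.2. Gluing the two phases

**Proposition 2.2.** *Let $L_1=\varepsilon^2\Delta'+\Delta''$, $L_2=\Delta'+\varepsilon^2\Delta''$ and $\alpha=\alpha(d,\varepsilon)$. Define*
$$w(x',x'')=\begin{cases}H_{\alpha+2}(x'/\varepsilon,\,x'')&\text{if }|x'|\le|x''|,\\ H_{\alpha+2}(x''/\varepsilon,\,x')&\text{if }|x'|\ge|x''|,\end{cases}\qquad w(0)=0.$$
*Then $w\in C^2(\mathbb R^{2d})$ solves $(\mathcal B_2)$.*

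*Proof.* Regard $w$ as a function of $s=|x'|$ and $t=|x''|$. The operator $t\partial_t-s\partial_s$ commutes with the dilation of $x'$. By (2.2) and (2.3), the first branch satisfies $\partial_tw=\partial_sw$ on $\{s=t\}$.

So $w$ is the even reflection, across the diagonal, of a smooth function whose normal derivative vanishes there. It is consequently $C^{2,1}_{loc}$ away from the origin. Being homogeneous of degree $2+\alpha$, it is $C^2$ in $\mathbb R^{2d}$.

In $\{s\le t\}$, (2.1) and (2.3) give
$$L_1w=0,\qquad L_2w=-(\varepsilon^{-2}-\varepsilon^2)(\alpha+2)(\alpha+d)\,H_\alpha(x'/\varepsilon,x'')\le0.\tag{2.4}$$
Exchanging $x'$ and $x''$ preserves $w$ and exchanges $L_1$ and $L_2$. This gives the equation in $\{s\ge t\}$. ∎

*Proof of Theorem 1.1 (1).* Given $\alpha\in(0,1)$, choose $\varepsilon$ with $\alpha(d,\varepsilon)=\alpha$. The Hessian of $w$ is homogeneous of degree $\alpha$ and Lipschitz on the sphere, so $w\in C^{2,\alpha}_{loc}$. Since $w(0,x'')=|x''|^{2+\alpha}$, no larger exponent is possible.

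Now fix the ellipticity ratio $\varepsilon^{-2}$. Let $\vartheta_0=\arctan(1/\varepsilon)>\pi/4$ and fix $\vartheta_1\in(\pi/4,\vartheta_0)$. The surface measure is proportional to $\sin^{d-1}(2\vartheta)\,d\vartheta$, and $\int_0^{\pi/4}\sin^{d-1}(2\vartheta)\,d\vartheta\ge1/(2d)$. Use the test function equal to $1$ on $[0,\vartheta_1]$ and decreasing linearly to $0$ on $[\vartheta_1,\vartheta_0]$. This gives
$$(2d-2)\alpha\le\lambda_1(\varepsilon)\le\frac{2d\,\sin^{d-1}(2\vartheta_1)}{\vartheta_0-\vartheta_1},$$
so $\alpha$ is exponentially small in $d$. ∎

### 2.3. The infinite competition limit

**Corollary 2.3.** *Let $\alpha\in(0,1)$, let $L_1,L_2,w$ be as above, and let $u_1,u_2$ be given by Lemma 1.2. Let $(U_k,V_k)$ be non-negative $H^1$ solutions of $(\mathcal P_k)$ in $\mathcal Q=(-1,1)^{2d}$ with boundary values $(u_1,u_2)$. Then $(U_k,V_k)\to(u_1,u_2)$ in $L^2(\mathcal Q)$. In particular, $(U_k)$ is bounded in $L^\infty$ but not in $C^{\alpha'}(B_{1/2})$ for any $\alpha'>\alpha$.*

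*Proof.* Such solutions exist by Schauder's fixed point theorem, and they are uniformly bounded because they are subsolutions. Testing the equation against cut-off functions gives $\int_{\mathcal Q}U_kV_k\to0$.

The functions $a=U_k-u_1$ and $b=V_k-u_2$ lie in $H^1_0(\mathcal Q)$ and satisfy $L_1a=L_2b$. The sine basis diagonalizes both operators, and the quotients of corresponding eigenvalues lie in $[\varepsilon^2,\varepsilon^{-2}]$. Hence
$$\varepsilon^2\max\left(\|a\|_2^2,\|b\|_2^2\right)\le\int ab=\int(U_kV_k-U_ku_2-V_ku_1)\le\int U_kV_k\to0.$$
Finally, $u_1(0,x'')=c|x''|^\alpha$ by (2.4). ∎

### 2.4. Three phases in the plane

*Proof of Theorem 1.1 (3).* Let $\varepsilon\in(0,1)$ and $L_1=\partial_{11}+\varepsilon^2\partial_{22}$. Let $L_2$ and $L_3$ be its rotations by $2\pi/3$ and $-2\pi/3$. Set
$$\psi=\arctan\frac{\sqrt3}{\varepsilon},\qquad\chi=\arctan(\sqrt3\,\varepsilon),\qquad\beta=1+\frac{\pi-\chi}{\psi}.$$
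Since $\psi+\chi<\pi$, we have $\beta>2$. Since $\tan(\pi-2\psi)=2\sqrt3\,\varepsilon/(3-\varepsilon^2)<\tan\chi$, we have $\beta<3$.

**Step 1: matching.** Let $\theta$ be the polar angle and $\zeta=x_1+ix_2/\varepsilon$. In the sector $\{|\theta|\le\pi/3\}=\{|\arg\zeta|\le\psi\}$, set $w=\operatorname{Re}\zeta^\beta$, so that $L_1w=0$.

On the ray $\theta=\pi/3$, the number $\partial_\theta\zeta=-x_2+ix_1/\varepsilon$ has argument $\pi/2+\chi$. So $\zeta^{\beta-1}\partial_\theta\zeta$ has argument $(\beta-1)\psi+\pi/2+\chi=3\pi/2$, and $\partial_\theta w=0$ on this ray. Since $w$ is even in $x_2$, reflection extends it to a $C^2$ function on $\mathbb R^2$ with the symmetries of an equilateral triangle.

**Step 2: sign of the other operators.** The reflection in the ray $\theta=\pi/3$ exchanges $L_1$ and $L_2$, so $L_2w=L_1w=0$ on this ray. In the sector, $L_2w$ is the real part of a complex multiple of $\zeta^{\beta-2}$. Therefore
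$$L_2w=\gamma\,|\zeta|^{\beta-2}\sin\big((\beta-2)(\psi-\arg\zeta)\big)\quad\text{for some }\gamma\in\mathbb R.$$
The sine is non-negative, because $2(\beta-2)\psi<\pi$. At the point $(1,0)$ we compute $L_2w=\frac34(\varepsilon^2-\varepsilon^{-2})\beta(\beta-1)<0$, so $\gamma<0$. Thus $L_2w\le0$ in the sector, and $L_3w\le0$ there by evenness in $x_2$.

By symmetry, $w$ solves $(\mathcal B_3)$ in $\mathbb R^2$. Since $w(x_1,0)=x_1^\beta$ for $x_1>0$, it is not $C^{2,1}$. ∎

## 3. Regularity of segregated states in dimension three

In the first two subsections, $n\ge3$ is arbitrary, $x=(x',x_n)$ and $\Sigma=\{x_n=0\}$.

### 3.1. A gradient inequality

**Lemma 3.1.** *Let $\nu$ be a finite non-negative measure with compact support in $\Sigma$, and let $U(x)=1-\int|x-y|^{2-n}d\nu(y)$. Assume $U>0$ in $\{x_n>0\}$. Then, in this half-space,*
$$\partial_nU\ge0,\qquad x_n|\nabla U|^2\le U\,\partial_nU.$$
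*Consequently $V=x_n/U$ is superharmonic there and non-decreasing in $x_n$.*

*Proof.* The sign of $\partial_nU$ is clear from the formula. We may replace $U$ by $U(\cdot+\epsilon e_n)$ and let $\epsilon\to0$ at the end. Then $U$ is smooth in the closed half-space, $\inf U>0$, $\partial_nU\ge0$ and $|\nabla U|\le C(1+|x|)^{1-n}$.

**Step 1: a linear inequality.** Write $(x_1,x_n)=(r\cos\phi,r\sin\phi)$ with $0<\phi\le\pi$. Let $U_0=\sqrt r\sin(\phi/2)$, which is harmonic. The quotient $g=U/U_0$ satisfies
$$\Delta g+\frac1r\,\partial_rg+\frac{\cot(\phi/2)}{r^2}\,\partial_\phi g=0.$$
Hence $G=\partial_\phi g=U_0^{-1}\big(\partial_\phi U-\frac12\cot(\phi/2)\,U\big)$ satisfies
$$\Delta G+\frac1r\,\partial_rG+\frac{\cot(\phi/2)}{r^2}\,\partial_\phi G=\frac{G}{2r^2\sin^2(\phi/2)}.\tag{3.1}$$

On $\{\phi=\pi\}$ we have $\partial_\phi U=-r\,\partial_nU\le0$, so $G\le0$. Wherever $G>0$, we have $\cot(\phi/2)\le2r|\nabla U|/U\le C$. At such points $\phi$ stays away from $0$, and $G\le C\sqrt r\,(1+|x|)^{1-n}$.

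A positive supremum of $G$ would therefore be attained at an interior point, which (3.1) forbids. So $G\le0$.

**Step 2: optimization.** Fix a point of the half-space. Step 1 holds after any translation or isometry in the variable $x'$. We can thus arrange that $-\partial_1U=|\nabla'U|$ at this point, while $\tau=\cot(\phi/2)$ takes any prescribed positive value.

Since $\partial_\phi=x_n(-\partial_1+\cot\phi\,\partial_n)$ and $\cot\phi=(\tau^2-1)/(2\tau)$, the inequality $G\le0$ becomes
$$\tau^2(U-x_n\partial_nU)-2\tau\,x_n|\nabla'U|+x_n\partial_nU\ge0\qquad\text{for all }\tau>0.$$
Hence $U\ge x_n\partial_nU$ and $x_n^2|\nabla'U|^2\le x_n\partial_nU\,(U-x_n\partial_nU)$. The latter is the claimed inequality. Finally,
$$\partial_nV=\frac{U-x_n\partial_nU}{U^2}\ge0,\qquad\Delta V=\frac{2\,(x_n|\nabla U|^2-U\partial_nU)}{U^3}\le0.\qquad∎$$

### 3.2. Segregation on a hyperplane

**Proposition 3.2.** *Let $v_1,v_2:B_4\to[0,1]$ be continuous and subharmonic, with $v_1v_2=0$ on $\Sigma\cap B_4$. Then*
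$$\sup_{B_r}v_1\cdot\sup_{B_r}v_2\le C(n)\,r\qquad\text{for }0<r<\tau:=\frac1{4\sqrt n}.$$

*Remark.* The pair $\operatorname{Re}\sqrt{\pm x_1+i|x_n|}$ shows that the power of $r$ is optimal. For pairs segregated on a hyperplane, Terracini, Verzini and Zilio [13] proved a monotonicity formula whose exponent is defined by an optimal partition problem. The proof below uses no such formula. The quadratic barrier of Step 2 is a standard device from the theory of the thin obstacle problem.

*Proof.* **Step 1: two barriers.** Fix $\epsilon>0$. Cover the compact set $\Sigma\cap\overline{B_2}\cap\{v_2\ge\epsilon\}$ by the relative interiors of finitely many closed discs of $\Sigma$ contained in $B_3\cap\{v_2>0\}$. Let $K$ be the union of these discs and $K^\circ$ its relative interior. Then $v_1=0$ on $K$, and $v_2<\epsilon$ on $(\Sigma\cap\overline{B_2})\setminus K^\circ$.

Let $1-U$ be the capacitary potential of $K$, with $U=1$ if $K$ is empty. The function $U$ is continuous and even in $x_n$. It vanishes on $K$ and is positive and harmonic elsewhere. Comparison with the disc of radius $3$ and Hopf's lemma give $c|x_n|\le U\le1$ in $B_2$, with $c=c(n)$.

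Let $V=|x_n|/U$, so that $V\ge|x_n|$. Near $K^\circ$, odd reflection and Hopf's lemma show that $U/|x_n|$ is smooth and positive. By Lemma 3.1, $V$ is thus smooth and superharmonic in the open set $\mathcal O=\{x_n\ne0\}\cup K^\circ$.

**Step 2: comparison.** For $|z'|\le1$, consider the cylinder and the harmonic polynomial
$$\mathcal Z=\{|x'-z'|<\tfrac12,\ |x_n|<\tau\},\qquad q=|x'-z'|^2-(n-1)x_n^2.$$
We have $8q\ge1$ on the lateral boundary of $\mathcal Z$, $8q\ge-\frac12$ on its top and bottom, and $q\ge0$ on $\Sigma$. For a large $C=C(n)$, the maximum principle gives
$$v_1\le CU+8q\ \text{ in }\mathcal Z\setminus K,\qquad v_2-\epsilon\le CV+8q\ \text{ in }\mathcal Z\cap\mathcal O.$$
Since $q(z',x_n)\le0$, we obtain $v_1\le CU$ and $v_2-\epsilon\le CV$ in $B_\tau\setminus\Sigma$.

**Step 3: conclusion.** Both $U$ and $V$ are non-decreasing in $|x_n|$. For $x\in B_r\setminus\Sigma$, Harnack's inequality then gives
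$$U(x)\le U(x',r)\le C\,U(0,r),\qquad V(x)\le\frac r{U(x',r)}\le\frac{Cr}{U(0,r)}.$$
Hence $\sup_{B_r}v_1\cdot(\sup_{B_r}v_2-\epsilon)\le Cr$. Let $\epsilon\to0$. ∎

### 3.3. Proof of Theorem 1.1 (2)

Assume $\|w\|_{L^\infty(B_1)}\le1$. Constants now depend on $L_1$ and $L_2$.

**Step 1: a common plane.** Let $A_1,A_2$ be the matrices of the operators. In suitable linear coordinates, $A_1=I$ and $A_2=\operatorname{diag}(b_1,b_2,b_3)$ with $b_1\le b_2\le b_3$. Multiplying $L_2$ by a positive number does not change $(\mathcal B_2)$, so we may assume $b_2=1$. The quadratic form
$$(A_1^{-1}-A_2^{-1})x\cdot x=(1-b_1^{-1})x_1^2+(1-b_3^{-1})x_3^2$$
then vanishes on a plane.

Take a basis of this plane which is orthonormal for both $A_1^{-1}$ and $A_2^{-1}$, and complete it to an orthonormal basis for each of them. This gives linear maps $T_1,T_2$ with $T_iT_i^{\mathsf T}=A_i$ and $T_1=T_2$ on $\Sigma$. This is the only step that requires $n=3$.

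Let $u_1,u_2,\mu$ be as in Lemma 1.2. By the Evans–Krylov theorem, $u_i\le C$ in $B_{7/8}$. Let $x_0\in B_{3/4}$ belong to $\Gamma=\{u_1=u_2=0\}$, and set $v_i(y)=u_i(x_0+T_iy)$. These functions are subharmonic in a ball of fixed radius, and $v_1v_2=0$ on $\Sigma$. After rescaling, Proposition 3.2 gives, for small $r$,
$$\sup_{B_r}v_1\cdot\sup_{B_r}v_2\le Cr.\tag{3.2}$$

**Step 2: the two phases have the same size.** Let $m_i(r)$ be the mean of $v_i$ over $\partial B_r$. Since $v_i(0)=0$,
$$m_i(r)=\frac1{4\pi|\det T_i|}\int_0^r\mu(x_0+T_iB_s)\,\frac{ds}{s^2}.$$
Choose $\kappa\ge1$ such that $T_1B_1\subset T_2B_\kappa$ and $T_2B_1\subset T_1B_\kappa$. The same measure $\mu$ appears for both phases, so $m_1(r)\le Cm_2(\kappa r)$. By subharmonicity,
$$\sup_{B_r}v_1\le Cm_1(2r)\le C\sup_{B_{2\kappa r}}v_2,$$
and the same holds with the indices exchanged. With (3.2), this yields $\sup_{B_r}v_i\le Cr^{1/2}$ for $i=1,2$.

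**Step 3: conclusion.** We have shown that $u_i\le C\operatorname{dist}(\cdot,\Gamma)^{1/2}$ in $B_{5/8}$. Away from $\Gamma$, $u_i$ is $L_i$-harmonic. Interior gradient estimates therefore bound $u_i$ in $C^{1/2}(B_{9/16})$. Schauder estimates for $L_1w=-u_2$ conclude the proof. ∎

## 4. Pucci's equation: sign of the change of degree

In this section $n=3$, $r=|x|$ and $P=x_1x_2x_3$. On $\mathbb S^2$, set $M=D^2P$ and $N=\|M\|_*$. We write $\langle\cdot\rangle$ for the mean over $\mathbb S^2$, and $A:B=\operatorname{tr}(AB)$.

### 4.1. Existence of a branch of homogeneous solutions

Call a function *invariant* if it is unchanged by permutations of the coordinates and by changes of two signs. The invariant spherical harmonics of degree $3$ are the multiples of $P$. Since $N$ is even, there is a unique invariant $\psi_1\in W^{2,4}(\mathbb S^2)$ such that
$$(\Delta_{\mathbb S}+12)\psi_1=-N,\qquad\langle P\psi_1\rangle=0.$$
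This function is even. The matrix $M$ is invertible wherever $P\neq0$, so we can define
$$J=\big\langle P\,\operatorname{sgn}(M):D^2(r^3\psi_1)\big\rangle.$$

**Proposition 4.1.** *For small $\delta>0$, $(\mathcal M_\delta)$ has a non-zero solution in $\mathbb R^3$ which is homogeneous of degree*
$$\beta=3-\frac{J}{7\langle P^2\rangle}\,\delta^2+o(\delta^2).$$

*Proof.* We look for $w=r^\beta(P+\psi)$, where $\psi\in W^{2,4}(\mathbb S^2)$ is invariant and $\langle P\psi\rangle=0$. With $\eta=\beta(\beta+1)-12$, the equation on the sphere is
$$(\Delta_{\mathbb S}+12)\psi+\eta P=-\eta\psi-\delta\|D^2w\|_*.\tag{4.1}$$
As a function of $(\psi,\eta)$, the left side is an isomorphism onto the invariant functions of $L^4(\mathbb S^2)$. On a ball of radius $C\delta$, the right side has Lipschitz constant $O(\delta)$, and at the center it has norm $O(\delta)$. The contraction principle gives a solution with $\|\psi\|_{W^{2,4}}+|\eta|\le C\delta$.

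The right side of (4.1) is then $-\delta N+O(\delta^2)$ in $L^4$. Hence $\psi=\delta\psi_1+O(\delta^2)$ and $\eta=O(\delta^2)$, and so
$$D^2w=M+\delta D^2(r^3\psi_1)+O(\delta^2)\quad\text{in }L^4(\mathbb S^2).$$

The norm $\|\cdot\|_*$ is Lipschitz, and its derivative at an invertible matrix $M$ is $\operatorname{sgn}(M)$. Multiply (4.1) by $P$ and use $\langle PN\rangle=0$. Dominated convergence gives
$$\eta\langle P^2\rangle=-\delta\big\langle P\,\|D^2w\|_*\big\rangle=-\delta^2J+o(\delta^2).$$
Since $\eta\sim7(\beta-3)$, this is the claimed expansion.

Finally, $w\in W^{2,4}_{loc}(\mathbb R^3)$ solves the equation almost everywhere. By Bony's maximum principle, it is a viscosity solution. ∎

### 4.2. Sign of the correction

**Proposition 4.2.** $J>0$.

*Proof.* The integrand of $J$ has all the symmetries of the cube. From now on we therefore work on the positive octant of $\mathbb S^2$, and $\langle\cdot\rangle$ and $\|\cdot\|$ denote the mean and the normalized $L^2$ norm there. Set
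$$Q=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2,\qquad Y=Q-\tfrac15,$$
so that $Y$ is a spherical harmonic of degree $4$. The formula
$$\langle x_1^{a_1}x_2^{a_2}x_3^{a_3}\rangle=\frac{\prod_i\Gamma\big(\frac{a_i+1}2\big)}{2\pi\,\Gamma\big(\frac{a_1+a_2+a_3+3}2\big)}$$
gives
$$\langle P\rangle=\tfrac1{4\pi},\quad\langle P^2\rangle=\tfrac1{105},\quad\langle P^3\rangle=\tfrac1{240\pi},\quad\langle PQ\rangle=\tfrac1{16\pi},\quad\langle PY\rangle=\tfrac1{80\pi},\quad\|Y\|^2=\tfrac4{525}.$$

**Step 1: the spectrum of $M$.** The characteristic polynomial of $M$ is $X^3-X-2P$. It has one positive root $\ell\in[1,2/\sqrt3]$ and two negative roots. Thus $N=2\ell$ and $\operatorname{sgn}M=2\Pi-I$, where $\Pi$ is the projection onto the positive eigenvector. With $s=\ell^2-1\in[0,\frac13]$ and $\omega=2+3s\le3$, we have
$$2P=\ell s,\qquad\omega\,\Pi=M^2+\ell M+sI,\qquad M^2=I+x\otimes x-2\operatorname{diag}(x_i^2).$$
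Since $|Mx|^2=4Q$ and $Mx\cdot x=6P$, it follows that
$$0\le\omega\,(1-\Pi x\cdot x)=2-4Q-s-3s^2.\tag{4.2}$$

**Step 2: decomposition of $N$.** The spherical harmonics of degree less than $6$ with the symmetries of the cube are spanned by $1$ and $Y$. Write $N=a_0+a_4Y+R$, where $R$ involves only degrees at least $6$. Clearly $a_0\ge2$.

On $[1,2/\sqrt3]$, the concave function $\ell-1-\frac45P=\frac75\ell-\frac25\ell^3-1$ takes its values in $[0,0.009]$. Hence $|N-2.009-\frac85P|\le0.009$. Projecting this inequality gives
$$a_4\ge\frac{\frac1{50\pi}-0.009\,\|Y\|}{\|Y\|^2}>0.73,\qquad\|R\|\le\frac85\Big(\frac1{105}-\frac{85}{1024\pi^2}\Big)^{1/2}+0.009<0.0625.$$
We have $\psi_1=-\frac{a_0}{12}+\frac{a_4}8Y+\psi_R$ with $(\Delta_{\mathbb S}+12)\psi_R=-R$. Split $J=J_0+J_4+J_R$ accordingly.

**Step 3: degree zero.** On the sphere, $D^2r^3=3(I+x\otimes x)$. So $J_0=\frac{a_0}2\langle P(1-\Pi x\cdot x)\rangle$. By (4.2) and $s\le2P$,
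$$J_0\ge\frac13\big\langle P(2-4Q-2P-12P^2)\big\rangle=\frac13\Big(\frac1{5\pi}-\frac2{105}\Big)>0.0148.$$

**Step 4: degree four.** Extend $Q$ as a quartic polynomial and let $h=Q/r$, so that the degree $3$ extension of $Y$ is $r^3Y=h-r^3/5$. On the sphere, direct differentiation gives
$$\Delta h=4-8Q,\qquad M:D^2h=8P+18PQ,\qquad M^2:D^2h=4-6Q+12Q^2-24P^2.$$
Moreover,
$$(2\Pi-I):D^2(r^3Y)=2\,\Pi:D^2h-\tfrac65(1+\Pi x\cdot x)+8Y.$$
Using Step 1, we obtain
$$\omega\,(2\Pi-I):D^2(r^3Y)=\tfrac{12}5+\big(24Q^2-\tfrac45Q\big)+\big(\tfrac{14}5s-\tfrac{38}5s^2-12s^3\big)+26sQ+18s^2Q.$$
The first parenthesis is at least $-\frac1{150}$. The second is concave on $[0,\frac13]$, hence at least $-0.36$. The right side is therefore at least $2$, and
$$J_4\ge\frac{a_4}8\cdot\frac23\,\langle P\rangle>0.0048.$$

**Step 5: the remainder.** Let $Z$ be a spherical harmonic with eigenvalue $E$. In polar coordinates, the blocks of $D^2(r^3Z)$ are $6Z$, $2\nabla_{\mathbb S}Z$ and $\nabla_{\mathbb S}^2Z+3Z\,\mathrm{Id}$. By Bochner's formula,
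$$\|D^2(r^3Z)\|^2=(E^2+E+54)\|Z\|^2,$$
and different degrees give orthogonal Hessians. For $E\ge42$ we have $(E^2+E+54)/(E-12)^2\le\frac{31}{15}$. Since the matrix $\operatorname{sgn}M$ has Frobenius norm $\sqrt3$,
$$|J_R|\le\sqrt{\tfrac3{105}}\,\sqrt{\tfrac{31}{15}}\,\|R\|<0.0152.$$

Altogether, $J>0.0148+0.0048-0.0152>0$. ∎

*Proof of Theorem 1.1 (4).* For small $\delta>0$, the solution of Proposition 4.1 has degree $\beta\in(2,3)$. Its Hessian is non-zero and homogeneous of degree $\beta-2<1$, so it is not Lipschitz at the origin. ∎

### 4.3. What remains open?

For two operators in dimension three, we do not know whether the exponent $1/2$ can be raised to $1$. Proposition 3.2 is sharp, so an improvement must use more than segregation on one plane.

We also do not know whether general convex equations in dimensions two and three admit an exponent independent of the ellipticity. By Theorem 1.1 (3), such an exponent would be smaller than $1$.

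## References

1. H. Brezis, L. C. Evans, *A variational inequality approach to the Bellman–Dirichlet equation for two elliptic operators*, Arch. Ration. Mech. Anal. 71 (1979).
2. L. Caffarelli, X. Cabré, *Fully nonlinear elliptic equations*, Amer. Math. Soc., 1995.
3. L. Caffarelli, D. De Silva, O. Savin, *Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D*, Arch. Ration. Mech. Anal. 228 (2018).
4. L. Caffarelli, U. Stefanelli, *A counterexample to $C^{2,1}$ regularity for parabolic fully nonlinear equations*, arXiv:math/0701769.
5. L. C. Evans, *Classical solutions of fully nonlinear, convex, second-order elliptic equations*, Comm. Pure Appl. Math. 35 (1982).
6. X. Fernández-Real, X. Ros-Oton, *Regularity theory for elliptic PDE*, EMS Press, 2022.
7. L. Girardin, G. Nadin, *Competition in periodic media: II – Segregative limit of pulsating fronts and "Unity is not Strength"-type result*, arXiv:1611.03237.
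8. D. Kriventsov, M. Soria-Carro, *A parabolic free transmission problem: flat free boundaries are smooth*, arXiv:2402.16805.
9. N. V. Krylov, *Boundedly inhomogeneous elliptic and parabolic equations*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
10. N. Nadirashvili, V. Tkachev, S. Vlăduţ, *A non-classical solution to a Hessian equation from Cartan isoparametric cubic*, Adv. Math. 231 (2012).
11. M. V. Safonov, *Unimprovability of estimates of Hölder constants for solutions of linear elliptic equations with measurable coefficients*, Mat. Sb. 132 (1987).
12. N. Soave, S. Terracini, *An anisotropic monotonicity formula, with applications to some segregation problems*, J. Eur. Math. Soc. 25 (2023).
13. S. Terracini, G. Verzini, A. Zilio, *Uniform Hölder bounds for strongly competing systems involving the square root of the Laplacian*, J. Eur. Math. Soc. 18 (2016).
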